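# Optimal exponents for approximating Euclidean k-means and k-median

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give randomized $(1+\varepsilon)$-approximation algorithms for Euclidean $k$-means and $k$-median that run in time $k^{O(k/\varepsilon)}\mathrm{poly}(n,d)$. Under Gap-ETH, this exponent is optimal up to a constant factor for every fixed $k\ge2$, whenever $\varepsilon\le k^{-\Omega(1)}$, and for every sufficiently small fixed $\varepsilon$. In particular, neither problem has an approximation scheme that is single-exponential in $k$. We also show that the exponent of the $n^{O(kd)}$ exact algorithm for $k$-means is optimal up to logarithmic factors once $d=\Omega(\log k)$. Finally, we prove unconditionally that the optimal list size for list $k$-means is $k^{\Theta(k/\varepsilon)}$.

## 1. Introduction

The input is a multiset $P$ of $n$ points in $\mathbb R^d$ and an integer $k\ge2$. The $k$-means problem asks for $k$ centers in $\mathbb R^d$ minimizing the sum of squared distances from the points to their nearest centers. The $k$-median problem uses unsquared distances.

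### Previous work

**Algorithms.** Jaiswal, Kumar and Sen [JKS12] used $D^2$-sampling to approximate $k$-means within $1+\varepsilon$ in time $nd\,2^{\tilde O(k^2/\varepsilon)}$. The best known exponent is $\tilde O(k/\varepsilon)$ [FMS07, JKY15], with a hidden factor of at least $\log(k/\varepsilon)$. For $k$-median, the best exponent recorded in [KM26] is $\tilde O(k/\varepsilon^2)$, although $\tilde O(k/\varepsilon)$ can presumably be extracted from coresets and [SV07].

**Lower bounds.** Standard reductions give $2^{\Omega(k)}$ for fixed $\varepsilon$ under Gap-ETH, and $2^{\Omega(1/\varepsilon)}$ for $k=2$; see [CKSS26]. Cohen-Addad, Karthik, Saulpic and Schwiegelshohn [CKSS26] excluded time $2^{(k/\varepsilon)^{1-\beta}}$, for every $\beta>0$, under a new hypothesis. Karthik and Minzer [KM26] refuted that hypothesis in the required regime and recovered the bound, for both objectives, under Almost ETH. Their supplementary material removes their restriction $k=\tilde\omega(1/\varepsilon)$. All these bounds are compatible with time $2^{O(k/\varepsilon)}$.

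**Exact algorithms.** Inaba, Katoh and Imai [IKI94] solve $k$-means in time $n^{O(kd)}$. The known lower bounds on the exponent are $(k^{1-\alpha}d^{(1+\alpha)/2})^{1-\beta}$ for $\alpha\in[0,1]$, in restricted ranges [CKSS26, KM26]. They interpolate between $k\sqrt d$ and $d$.

**Lists.** List $k$-means asks for a list of $k$-tuples of centers with the following property. For any fixed partition of $P$ into $k$ parts, with probability at least $1/2$, some tuple serves the parts at cost at most $1+\varepsilon$ times the cost of using their means. Bhattacharya, Jaiswal and Kumar [BJK15] placed the optimal list size between $2^{\tilde\Omega(k/\sqrt\varepsilon)}$ and $2^{\tilde O(k/\varepsilon)}$.

### Results

**Theorem 1.** Euclidean $k$-means and $k$-median have randomized $(1+\varepsilon)$-approximation algorithms running in time $k^{O(k/\varepsilon)}\mathrm{poly}(n,d)$. For $k$-means the time is $nd\,k^{O(k/\varepsilon)}$.

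A *formula* will mean a 3-CNF formula with $m$ clauses, each on three distinct variables, in which every variable occurs exactly five times. It is *far* if every assignment violates at least $\delta m$ clauses. Randomized **Gap-ETH** [Din16, MR17] says that, for some constant $\delta>0$, distinguishing satisfiable from far formulas takes randomized time $2^{\Omega(m)}$. The regular form used here follows by the linear-size reductions of [PY91, Fei98]. We fix this $\delta$ and put

$$\Lambda(k,\varepsilon)=k\log k+\frac k\varepsilon\log\min\{k,1/\varepsilon\}.$$

**Theorem 2.** There are constants $c,\varepsilon_0>0$ such that, for all $k\ge2$ and $\varepsilon\le\varepsilon_0$, distinguishing satisfiable from far formulas with $m\le c\Lambda(k,\varepsilon)$ clauses reduces in randomized time $\mathrm{poly}(k/\varepsilon)$ to $(1+\varepsilon)$-approximating $k$-means. The same holds for $k$-median.

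Under Gap-ETH, the optimal running time is therefore $k^{\Theta(k/\varepsilon)}\mathrm{poly}(n,d)$ in each of these regimes:

- $k\ge2$ is fixed and $\varepsilon\to0$, with constants independent of $k$;
- $\varepsilon\le k^{-\gamma}$ for a fixed $\gamma>0$;
- $\varepsilon\le\varepsilon_0$ is fixed and $k\to\infty$, with constants depending on $\varepsilon$.

In particular, time $f(\varepsilon)^k\mathrm{poly}(n,d)$ is impossible for every function $f$. One range is not settled: when $1/\varepsilon$ is unbounded but $k^{o(1)}$, our two exponents differ by a factor $O(\min\{1/\varepsilon,\ \log k/\log(1/\varepsilon)\})$.

**Theorem 3.** There is a constant $C_0$ such that, under Gap-ETH, for $k\ge2$ and $d\ge C_0\log k$, exact $k$-means on $O(kd)$ points in $\mathbb R^d$ requires time $2^{\Omega(kd/\log k)}$. If also $d\ge k^{\Omega(1)}$, it requires time $2^{\Omega(kd)}$. In particular, no exact algorithm runs in time $n^{o(kd/\log^2(kd))}$.

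As with Theorem 2, the reduction works for each pair of parameters. By Dinur's quasi-linear PCP [Din07], both theorems give lower bounds under randomized ETH at the loss of a polylogarithmic factor in the exponent.

**Theorem 4.** For all $k\ge2$ and $\varepsilon\le\varepsilon_0$, the optimal worst-case list size for list $k$-means is $k^{\Theta(k/\varepsilon)}$.

## 2. The algorithm

Earlier $D^2$-sampling algorithms draw a large sample for each center and guess a subset of it. We draw one sample of size $O(k/\varepsilon)$ for all centers together and guess its cluster labels.

Fix a finite set $A$ of *seeds*. Let $a(p)$ be the seed nearest to $p$, and put $r_p=p-a(p)$. Fix also a distribution $\pi$ on $P$, a number $\Phi>0$ and an integer $\tau\ge10$. Draw $M=k\tau$ independent samples $p_1,\dots,p_M$ from $\pi$. List all tuples $(c_1,\dots,c_k)$ of the form

$$c_i=(\text{an average of }\tau\text{ seeds})+\theta_i\Phi\frac{v_i}{\|v_i\|^2},\qquad v_i=\frac\Phi M\sum_{j\in J_i}\frac{r_{p_j}}{\|r_{p_j}\|^2}.$$

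Here seeds may repeat, $J_1,\dots,J_k\subseteq[M]$ are disjoint, $\theta_i\in\{0,\frac1M,\dots,4\}$, and $x/\|x\|^2$ means $0$ when $x=0$. The list has at most $(k+1)^M|A|^M(4M+1)^k$ members. This is $k^{O(k\tau)}$ when $|A|=O(k)$.

**Lemma 5.** Let $C_1,\dots,C_k\subseteq P$ be disjoint. Give their points weights $\omega_p>0$ with $\omega_p\|r_p\|^2\le\Phi\pi_p$. Let $C_i$ have total weight $H_i$ and weighted mean $\mu_i$, and put $V=\sum_i\sum_{p\in C_i}\omega_p\|p-\mu_i\|^2$. With probability at least $0.9$, some listed tuple satisfies

$$\sum_iH_i\|c_i-\mu_i\|^2\le(39\Phi+6V)/\tau .$$

Empty sets $C_i$ are ignored, and their $c_i$ may be any seeds.

*Proof.* Write $\mu_i=\bar a_i+u_i/H_i$, where $\bar a_i$ is the weighted mean of $a(p)$ over $C_i$ and $u_i=\sum_{p\in C_i}\omega_pr_p$. Note that $\sum\omega_p\|r_p\|^2\le\Phi$. We bound three errors.

*Seeds.* Average $a(p)$ over $\tau$ independent $\omega$-weighted samples from $C_i$, as in [IKI94]. The variance formula shows that there are averages $a_i'$ with
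$$\sum_iH_i\|a_i'-\bar a_i\|^2\le\frac1\tau\sum_i\sum_{p\in C_i}\omega_p\|a(p)-\mu_i\|^2\le\frac{2\Phi+2V}\tau .$$

*Residuals.* We use a rejection coupling, as in [JKS12]. If $p_j=p\in C_i$, put $j$ in $J_i$ with probability $\omega_p\|r_p\|^2/(\Phi\pi_p)$. Then $\mathbb Ev_i=u_i$, and
$$\mathbb E\|v_i-u_i\|^2\le\frac1M\sum_{p\in C_i,\ r_p\ne0}\frac{\omega_p\|r_p\|^2}{\Phi}\cdot\frac{\Phi^2}{\|r_p\|^2}\le\frac{\Phi H_i}M .$$
By Markov's inequality, $\sum_i\|v_i-u_i\|^2/H_i\le10\Phi/\tau$ with probability at least $0.9$. Assume this event.

*Scales.* Put $\theta_i^*=\|v_i\|^2/(H_i\Phi)$, so that $v_i/H_i=\theta_i^*\Phi v_i/\|v_i\|^2$. Cauchy–Schwarz gives $\|u_i\|^2\le H_i\Phi$, and hence $\theta_i^*\le2+20/\tau\le4$. Round $\theta_i^*$ down to a multiple $\theta_i$ of $1/M$. The resulting squared error, multiplied by $H_i$, is $\Phi(\theta_i^*-\theta_i)^2/\theta_i^*\le\Phi/M$ (or zero if $v_i=0$). These errors sum to at most $\Phi/\tau$.

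Now apply $\|x+y+z\|^2\le3(\|x\|^2+\|y\|^2+\|z\|^2)$. ∎

**Proof of Theorem 1 for $k$-means.** By [ADK09], $O(k)$ points chosen by $D^2$-sampling have cost at most $20\,\mathrm{OPT}$ with constant probability. Let $A$ be the best of $O(1)$ trials, so that this holds with probability $0.99$. Put $\Phi=\sum\|r_p\|^2$, $\pi_p=\|r_p\|^2/\Phi$ and $\omega_p=1$. If $\Phi=0$, only the seed averages are needed.

Every partition has cost $V\ge\mathrm{OPT}$. Serving it by $(c_i)$ costs $V+\sum_i|C_i|\|c_i-\mu_i\|^2$, which Lemma 5 bounds by $(1+786/\tau)V$. Take $\tau=\lceil786/\varepsilon\rceil$ and return the best listed tuple. Since the partition was arbitrary, this also proves the upper bound in Theorem 4. ∎

**Proof of Theorem 1 for $k$-median.** In randomized polynomial time, replace $P$ by $\mathrm{poly}(k/\varepsilon)$ points with weights $w_p>0$ that preserve the cost of every $k$ centers within $1\pm\varepsilon$ [HV20]. Let $C_i,\mu_i$ be optimal clusters and centers for this weighted set.

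Let $A$ consist of a point of the set nearest to each $\mu_i$. We try all $\mathrm{poly}(k/\varepsilon)^k\le k^{O(k/\varepsilon)}$ possibilities for $A$. For $p\in C_i$ we have $\|r_p\|\le2\|p-\mu_i\|$. Put $\Phi=2\sum w_p\|r_p\|\le4\,\mathrm{OPT}$ and $\pi_p=2w_p\|r_p\|/\Phi$. If $\Phi=0$, then $A$ is optimal.

If $\mu_i$ is a data point, it is a seed, so we use it as a center and omit its cluster. In the other clusters use Weiszfeld's weights $\omega_p=w_p/\|p-\mu_i\|$. They satisfy the hypothesis of Lemma 5. The first-order optimality condition says that $\mu_i$ is the $\omega$-weighted mean of $C_i$, and so $V\le\mathrm{OPT}$. By AM–GM,
$$\sum_{p\in C_i}w_p\|p-c_i\|\le\frac12\sum_{p\in C_i}\omega_p\big(\|p-c_i\|^2+\|p-\mu_i\|^2\big)=\sum_{p\in C_i}w_p\|p-\mu_i\|+\frac{H_i}2\|c_i-\mu_i\|^2 .$$
The total excess is at most $81\,\mathrm{OPT}/\tau$. Take $\tau=\Theta(1/\varepsilon)$ and rescale $\varepsilon$. ∎

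**Proof of the lower bound in Theorem 4.** Let $w=\lfloor1/(200\varepsilon)\rfloor$ and $n=kw$, and let $P$ be the standard basis of $\mathbb R^n$. A partition into parts of size $w$ has cost $n-k$. An ordered tuple serving it must therefore satisfy $w\sum_i\|c_i-\mu_i\|^2\le\varepsilon n$.

Label the basis vector $p$ by an index $i$ maximizing the coordinate $c_i(p)$. Each wrong label contributes at least $1/(2w^2)$ to $\sum_i\|c_i-\mu_i\|^2$. So at most $2w\varepsilon n\le n/100$ labels are wrong. Consequently one ordered tuple serves at most $\sum_{j\le n/100}\binom njk^j\le k^{n/10}$ labelled partitions.

The balanced multinomial coefficient is the largest one, so there are at least $k^n/\binom{n+k}k\ge k^n/(e(w+1))^k$ balanced labelled partitions. Some outcome of the list serves half of them. Allowing for the $k!$ orders of a tuple, its size is at least
$$\tfrac12k^{0.9n}/(ek(w+1))^k\ge k^{n/2}$$
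when $w$ is large. ∎

## 3. The lower-bound framework

Define the *gain* of a nonempty cluster by
$$\operatorname{gain}(C)=\frac1{|C|}\Big\|\sum_{x\in C}x\Big\|^2=\frac1{|C|}\sum_{x,y\in C}\langle x,y\rangle .$$
Let $G_k$ be the maximum total gain of a partition into at most $k$ clusters. The optimal $k$-means cost is $\sum_x\|x\|^2-G_k$.

A *$(k,D)$-reduction* maps a formula, in randomized time $\mathrm{poly}(m,k,D)$, to $n$ points of norm $O(1)$ and a threshold $G^*=\Omega(n/D)$. With probability at least $0.99$, the output must satisfy

- $G_k\ge(1+\delta')G^*$ if the formula is satisfiable;
- $G_k\le G^*$ if the formula is far.

Here $\delta'>0$ and the implied constants depend only on $\delta$. All gaps are at least inverse polynomial, so irrational coordinates may be rounded. Formulas of bounded size can be solved directly.

**Proposition A.** There is a constant $Q_0$ such that, for all integers $k,D\ge Q_0$, formulas with $m\le kD\lfloor\frac15\log_7\min\{k,D\}\rfloor$ have a $(k,D)$-reduction with $n=O(kD\log k)$.

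**Proposition B.** There is a $(k,1)$-reduction with $k=O(m/\log m)$.

**Proposition C.** There is a $(2,m)$-reduction with $O(m)$ points in dimension $O(m)$.

**Proof of Theorem 2.** After a $(k,D)$-reduction, the $k$-means optimum is $O(n)$ and has an additive gap of $\Omega(n/D)$. A $(1+c'/D)$-approximation distinguishes the two cases, for a small constant $c'$.

For $k$-median we use private coordinates, as in [KM26]. Suppose all squared norms are at most $B$, and let $T^2>9B$. Replace each point $x$ by $J$ copies. Give each copy its own new coordinate, with value $\sqrt{T^2-\|x\|^2}$. We claim that the $k$-median optimum satisfies
$$JnT-\frac{JG_k}{2T(1-9B/T^2)}-kT\ \le\ \mathrm{OPT}\ \le\ JnT-\frac{JG_k}{2T}.\tag{1}$$

For the upper bound, use the old optimal means and the inequality $z\le(z^2+T^2)/(2T)$.

For the lower bound, take optimal centers in the convex hull of the points. Each has the form $(c,y)$ with $\|c\|^2\le B$ and $\|y\|_1\le T$. Replacing $y$ by $0$ increases the distance to a copy $p$ by at most $|y_p|$, so it increases the total cost by at most $kT$. The distance is then
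$$\sqrt{T^2-u}\ge T-\frac u{2T}-\frac{u^2}{2T^3},\qquad u=2\langle x,c\rangle-\|c\|^2,\quad u^2\le9B\|c\|^2.$$
Over a cluster with mean $\mu$ in the old coordinates,
$$\sum(u+u^2/T^2)\le|C|\big(2\langle\mu,c\rangle-(1-9B/T^2)\|c\|^2\big)\le\frac{|C|\|\mu\|^2}{1-9B/T^2}.$$
Replication multiplies the maximum gain by $J$, so (1) follows. Taking $T$ to be a large constant and $J$ a large polynomial leaves a relative gap of $\Omega(1/D)$.

For either objective, we can increase the number of clusters without changing the optimum by adding distant isolated points. Proposition B therefore handles $m\le c\,k\log k$. The second term of $\Lambda$ is handled by Proposition A with $D=\lfloor c'/\varepsilon\rfloor$ when $k\ge Q_0$, and by Proposition C when $k<Q_0$. One of the two terms is at least $\Lambda/2$. ∎

**Proof of Theorem 3.** For $k<Q_0$, use Proposition C and isolated points. Otherwise apply Proposition A with $D=\lfloor c'd/\log k\rfloor$, which is at least $Q_0$ if $C_0$ is large. Then project by a matrix $\Pi$ with $d$ rows and independent uniform entries $\pm1/\sqrt d$.

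The matrix deviation inequality [LMPV17] states that, for a set $T$ of radius $O(1)$ and Gaussian width $w(T)$,
$$\sup_{x\in T}\big|\|\Pi x\|-\|x\|\big|=O\big((w(T)+u)/\sqrt d\big)$$
with probability at least $1-2e^{-u^2}$.

For $j\ge1$, let $T_j$ consist of the means of all subsets containing at least $2^{-j}n$ points. For a standard Gaussian vector $g$ and $\lambda>0$, Jensen's inequality gives
$$\sup_{\mu\in T_j}\langle g,\mu\rangle\le\lambda^{-1}\ln\Big(\frac{2^j}n\sum_xe^{\lambda\langle g,x\rangle}\Big).$$
Taking expectations with $\lambda=\sqrt j$ gives $w(T_j)=O(\sqrt j)$.

Apply the deviation inequality to every $T_j$ with $u=3\sqrt j$. With probability at least $0.99$, the norm of the mean of every cluster $C$ changes by $O(\sqrt{\log(2n/|C|)/d})$. Every partition into at most $k$ clusters has $\sum_C|C|\log(2n/|C|)=O(n\log k)$. By the triangle inequality, $\sqrt{G_k}$ therefore changes by $O(\sqrt{n\log k/d})$.

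For small $c'$ this preserves the gap. So exact $k$-means on $O(kd)$ points in $\mathbb R^d$ decides formulas with $\Omega(kD\log\min\{k,D\})$ clauses, which gives both bounds. ∎

## 4. Proof of Proposition A

We cut the formula into $kD$ groups of logarithmically many clauses and give each group one coordinate. The identity of the cluster that uses this coordinate will encode an assignment to the whole group. The use of random color coordinates comes from [CKSS26]; here we color assignments to groups instead of vertices.

Put $Q=\min\{k,D\}$, $L=\lfloor\frac15\log_7Q\rfloor$ and $R=7^L\le Q^{1/5}$. In this section $o(\cdot)$ refers to $Q\to\infty$.

### 4.1 An exact cover instance

Make a *node* for each clause. For every two clauses $u<v$ and every variable they share, make a *wire*. It consists of two *items*, numbered $0$ and $1$, both incident to $u$ and $v$. Each node has 12 wires. Give it also 12 private items.

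Each satisfying assignment of a clause defines an *option*, consisting of the node's private items and one item from each of its wires. On a wire between $u<v$ whose variable is given value $z$, node $u$ takes item $z$ and node $v$ takes item $1-z$. So a node has at most 7 options, each containing 24 of its 36 incident items.

A satisfying assignment of the formula gives options that partition the items. If two chosen options disagree on a variable, they leave an item of the corresponding wire uncovered. For a far formula, any choice of options disagrees on at least $\delta m/5$ variables.

Take $\lfloor kDL/m\rfloor$ disjoint copies of this instance. Pad to exactly $kDL$ nodes with dummy nodes, each having 24 private items that form its only option. There are now $N=24kDL$ items. In the far case, any choice of one option per node leaves at least $\delta_1N$ items uncovered, where $\delta_1=\delta/240$.

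Partition the nodes uniformly at random into $kD$ *groups* of size $L$. Put $s=24L$ and $W=Ds=N/k$. A *label* $a$ consists of a group and one option for each of its nodes. Let $S_a$ be the union of these options, so that $|S_a|\le s$. A group has at most $R$ labels and at most $3s/2$ incident items.

### 4.2 The points

Give each label $a$ an independent uniform color $h(a)\in[k]$. For an item $p$, let $\Gamma_p$ be its set of incident groups, and let
$$A_p=\{h(a):p\in S_a\}.$$
Then $|\Gamma_p|\le2$ and $|A_p|\le2R$. For each color $i$, add $W$ *anchors* $p$ with $\Gamma_p=\emptyset$ and $A_p=\{i\}$.

Let $K$ be a large constant, chosen below. The $2N$ points are
$$x_p=\big(\mathbf 1_{\Gamma_p},\ \sqrt{K/D}\,\mathbf 1_{A_p}\big)\in\mathbb R^{kD+k}.$$
For large $Q$ their squared norms are at most 3.

The gain splits into a *group gain* and a *color gain*, according to the two blocks of coordinates. Write $Y_C=\sum_{p\in C}\mathbf 1_{\Gamma_p}$. Since $\sum_{p'}|\Gamma_p\cap\Gamma_{p'}|\le3s$, every set $C$ satisfies
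$$\|Y_C\|^2\le3s|C|.\tag{2}$$

We need two estimates on the random choices.

*Color pairs.* Let $n_{ij}$ count the points with $i,j\in A_p$, and put $Z=\sum_{i\ne j}n_{ij}^2$. Thus $Z$ counts ordered pairs of points together with an ordered pair of distinct common colors. At most $3sN$ pairs of items share a group, and each contributes at most $4R^2$. Any other pair of items has independent color sets and contributes at most $16R^4/k^2$ in expectation. Hence
$$k\,\mathbb EZ/N^2\le12R^2/D+16R^4/k=o(1).$$

*Exceptional pairs.* Call an ordered pair $(p,p')$ of items *exceptional* in either of these cases:

- they share two groups;
- they share a group, and $p\in S_a$, $p'\in S_{a'}$ for two distinct labels of the same color.

Only $O(N)$ pairs share a node, and any other pair shares two groups with probability $O((kD)^{-2})$. So the expected number of exceptional pairs is $O(N+s^2+sNR^2/k)=o(sN)$.

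By Markov's inequality, with probability $1-o(1)$,
$$\sqrt{kZ}=o(N),\quad\text{and there are }o(sN)\text{ exceptional pairs.}\tag{3}$$

### 4.3 Satisfiable formulas

Fix a satisfying assignment. It gives one label per group, and the corresponding sets $S_a$ have size $s$ and partition the items. Let cluster $i$ consist of the anchors of color $i$ and the chosen sets of color $i$.

Coordinate $i$ alone contributes $K/D$ per point of cluster $i$. So the total color gain is at least $2NK/D=2Kks$.

The number $\ell_i$ of items in cluster $i$ is distributed as $s\cdot\mathrm{Bin}(kD,1/k)$, so $\mathbb E|\ell_i-W|\le W/\sqrt D$. With probability $1-o(1)$, the group gain is therefore at least
$$\sum_i\frac{s\ell_i}{W+\ell_i}\ge s\sum_i\Big(\frac12-\frac{|\ell_i-W|}{2W}\Big)=\Big(\frac12-o(1)\Big)ks .$$
Thus $G_k\ge(2K+\frac12-o(1))ks$.

### 4.4 Far formulas

Assume (3), and consider a partition with gain at least $2Kks$. Give each cluster a color that lies in $A_p$ for as many of its points as possible. Call $p$ a *violator* if the color of its cluster is not in $A_p$. Let $V$ be the number of violators.

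**Step 1: there are few violators.** Fix a cluster $C$. Let $f_i$ be the fraction of its points with $i\in A_p$, and $f_{ij}$ the fraction with $i,j\in A_p$. Put
$$\sigma=\sum_if_i^2=\mathbb E_{p\in C}\sum_{i\in A_p}f_i .$$
Two applications of Cauchy–Schwarz give
$$\sigma^2\le\mathbb E_{p\in C}\Big(\sum_{i\in A_p}f_i\Big)^2=\sum_if_i^3+\sum_{i\ne j}f_{ij}f_if_j\le\sigma\Big(\max_if_i+\Big(\sum_{i\ne j}f_{ij}^2\Big)^{1/2}\Big).$$
The color gain of $C$ is $(K/D)|C|\sigma$. Sum over the clusters, using Cauchy–Schwarz and $\sum_C(|C|f_{ij})^2\le n_{ij}^2$. This gives
$$\text{color gain}\le\frac KD\big(2N-V+\sqrt{kZ}\big)=Kks\,\big(2-V/N+o(1)\big).\tag{4}$$
By (2), the group gain is at most $3ks$. Hence $V\le(3/K+o(1))N\le\beta^2kW$, where $\beta=2/\sqrt K\le1/2$.

**Step 2: most clusters contain their anchors.** Call a cluster *good* if it has at least $(1-\beta)W$ anchors and at most $\beta W$ violators.

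At least $(1-\beta)k$ colors have at most $\beta W$ violating anchors. Each of these is the color of some cluster. As there are at most $k$ clusters, at least $(1-2\beta)k$ of these colors are used by exactly one cluster, which then contains at least $(1-\beta)W$ anchors. Also, at most $\beta k$ clusters have more than $\beta W$ violators. So at most $3\beta k$ clusters are not good, and by (2) their group gain is at most $9\beta ks$.

For a good cluster $C$, let $C^\circ$ be its set of non-violating items. Then $|C|\ge(1-\beta)(W+|C^\circ|)$. Applying (2) to $C^\circ$ and to the violators gives
$$\frac{\|Y_C\|^2}{|C|}\le\frac{\|Y_{C^\circ}\|^2}{W+|C^\circ|}+O(\sqrt\beta\,s).\tag{5}$$

**Step 3: decoding.** Give each $p\in C^\circ$ an *owner*: a label $a$ that has the color of $C$ and satisfies $p\in S_a$. Let $sz_C$ be the number of ordered pairs in $C^\circ$ with the same owner. Since $|S_a|\le s$, we have $z_C\le|C^\circ|$.

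A non-exceptional pair in $C^\circ$ contributes at most 1 to $\|Y_{C^\circ}\|^2$, and contributes only if its owners coincide. Use (3), (5) and the inequality $z/(W+z)\le\frac14+\frac z{4W}$. The total group gain is at most
$$\frac{ks}4+\frac s{4W}\sum_{C\text{ good}}z_C+\big(O(\sqrt\beta)+o(1)\big)ks .\tag{6}$$

Let $n_a$ be the number of items owned by $a$, so that $\sum_Cz_C\le\frac1s\sum_an_a^2$. In each group choose a label with the largest $n_a$. Since the formula is far, the chosen labels own at most $(1-\delta_1)N$ items in total. Every other label has $n_a\le3s/4$, because its group has at most $3s/2$ incident items. Therefore
$$\sum_Cz_C\le(1-\delta_1/4)N .$$

Together with (4) and (6), this bounds the gain by
$$\Big(2K+\frac12-\frac{\delta_1}{16}+O(K^{-1/4})+o(1)\Big)ks .$$
Choose $K$ large, and then $Q_0$ large. Proposition A follows with $G^*=(2K+\frac12-\frac{\delta_1}{32})ks$. ∎

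## 5. Proof of Proposition B

The reduction of [ACKS15] from vertex cover maps an edge $uv$ to the sum of two basis vectors. It spends one center on each vertex of the cover. We replace the basis vectors by vectors for which one center can serve $L=\Theta(\log m)$ vertices, but essentially no more. There will be so many such $L$-sets that they nearly tile a randomly placed vertex cover.

### 5.1 A code with many sunflowers

Let $q$ be a power of 16. Products of words are taken coordinatewise.

**Fact** (one-point codes on the Garcia–Stichtenoth tower [GS96, SAKSD01]). For each length $b=q^{i/2}(\sqrt q-1)$, $i\ge1$, there are linear codes $\mathcal C_0\subseteq\dots\subseteq\mathcal C_{b-1}\subseteq\mathbb F_q^b$, constructible in time $\mathrm{poly}(b)$, such that:

- $\mathcal C_j\,\mathcal C_{j'}\subseteq\mathcal C_{j+j'}$ when $j+j'<b$;
- a nonzero word of $\mathcal C_j$ has at most $j$ zeros;
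- $\dim\mathcal C_j\ge j-2b/\sqrt q$.

Put $t=bq^{-1/4}$. Call two distinct words *close* if they agree in at least $6t/5$ positions. A hypergraph is *linear* if any two points lie in at most one hyperedge. We call its hyperedges *lines*.

**Lemma 6.** For each $\eta\in(0,0.1)$ there is a $q$ such that the following holds for all large lengths $b$ and all $2\le L\le b$. In time $2^{O(b)}$ one can construct a set $X\subseteq\mathbb F_q^b$ and a linear, $L$-uniform, $R$-regular hypergraph on $X$, with $R\ge q^{\eta t/2}$, such that:

(a) distinct words of $X$ agree in at most $(\frac43+\eta)t$ positions;

(b) for any two close words of $X$, at most $L$ words of $X$ are close to both;

(c) words on a common line agree in at least $(\frac43-\eta)t$ positions.

The construction starts from a word that is near exponentially many codewords. This idea comes from locally dense codes [DMS03], which were used for geometric hardness in [KM19].

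*Proof.* In this proof, $o(t)$ denotes a quantity bounded in absolute value by $\xi(q)t$ for all $b\ge b_0(q)$, where $\xi(q)\to0$ as $q\to\infty$. Factors $2^{O(t)}$ and $\mathrm{poly}(b)$ are thus $q^{o(t)}$. Put $\gamma=3b/\sqrt q=o(t)$. We use two counting facts.

1. We have $\binom bj\le q^{j/4}(1+q^{-1/4})^b\le q^{j/4+o(t)}$. For $1\le j\le2t$ we also have $\binom bj\ge(b/j)^j\ge q^{j/4-o(t)}$.
2. At most $q^{\max(t+1-j,0)}$ words of $\mathcal C_t$ take prescribed values at $j$ given positions.

Fix $E\subseteq\mathcal C_\gamma$ of size $L$, which is possible because $\dim\mathcal C_\gamma\ge b/\sqrt q$. Choose $w\in\mathbb F_q^b$ uniformly at random, and let
$$X=\{ew-f:\ e\in E,\ f\in\mathcal C_t\}.$$

*Property (a).* The difference of the words indexed by two distinct pairs has the form $ew-f$, with $e\in E-E$ and $(e,f)\ne(0,0)$. If $e=0$, it has at most $t$ zeros. Otherwise, outside at most $\gamma$ positions, its coordinates vanish independently with probability $1/q$.

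Put $j=\lceil(\frac43+\eta)t\rceil-\gamma$. Some difference has too many zeros with probability at most
$$L^2q^{t+1}\binom bjq^{-j}\le q^{-3\eta t/4+o(t)}.$$
Outside this event (a) holds, and distinct pairs $(e,f)$ give distinct words.

*Property (b).* Suppose $x_0,x_1,x_2$ are pairwise close. Write $z_i=x_i-x_0=e_iw-f_i$ for $i=1,2$. Closeness forces $e_1$, $e_2$ and $e_1-e_2$ to be nonzero. We show that, with high probability, every such triple satisfies
$$e_1f_2=e_2f_1.\tag{7}$$

Suppose (7) fails. Discard the at most $3\gamma$ positions where $e_1$, $e_2$ or $e_1-e_2$ vanishes. Let $S$ be the set of remaining positions where $z_1=z_2=0$, and put $j=|S|$. The nonzero word $e_1f_2-e_2f_1\in\mathcal C_{t+\gamma}$ vanishes on $S$, so $j\le t+\gamma$.

At each remaining position outside $S$, at most one of $z_1,z_2,z_1-z_2$ vanishes. So there are three further disjoint sets, each of size $j'=\lceil6t/5\rceil-3\gamma-j$, on which these three words respectively vanish.

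We take a union bound. There are:

- $q^{t+o(t)}$ choices of $e_1,e_2,f_1$;
- $q^{(j+3j')/4+o(t)}$ choices of the four sets;
- $q^{t-j+o(t)}$ choices of $f_2$, since its values on $S$ are now prescribed.

Each choice prescribes $j+3j'$ coordinates of $w$. The exponent of $q$ in the resulting bound is
$$2t-j-\tfrac34(j+3j')+o(t)=-\tfrac7{10}t+\tfrac j2+o(t)\le-\tfrac t5+o(t).$$
Summing over $j$, we find that (7) holds for all pairwise close triples except with probability $q^{-t/5+o(t)}$.

Given $x_0$ and $x_1$, there are at most $L$ choices for $e_2$. Equation (7) then prescribes $f_2$ on at least $b-\gamma>t$ positions, which determines it. This proves (b).

*Many codewords near $w$.* Put $a=\lceil(\frac43-\eta)t\rceil$. Let $Z$ count the pairs $(h,S)$ with $h\in\mathcal C_{t-\gamma}$, $|S|=a$ and $h=w$ on $S$. Then
$$\mathbb EZ=|\mathcal C_{t-\gamma}|\binom baq^{-a}\ge q^{3\eta t/4-o(t)}.$$

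Condition on one pair $(h,S)$ being counted, and classify pairs $(h',S')$ by $j=|S\cap S'|$. The word $h'$ must agree with $h$ on $S\cap S'$. So the conditional expectation of $Z$ is at most
$$\sum_{j=0}^a\binom aj\binom b{a-j}q^{\max(t+1-j,0)-(a-j)}\le\max_{0\le j\le a}q^{\max(t-j,0)-\frac34(a-j)+o(t)}\le q^{3\eta t/4+o(t)}.$$
Thus $\mathbb EZ^2\le q^{o(t)}(\mathbb EZ)^2$. By the Paley–Zygmund inequality, $Z\ge\mathbb EZ/2$ with probability at least $q^{-o(t)}$.

For large $q$ this exceeds the sum of the two failure probabilities above. So some $w$ satisfies (a), (b) and $Z\ge\mathbb EZ/2$. We find it by exhaustive search.

*The lines.* Let $H$ be the set of $h\in\mathcal C_{t-\gamma}$ that agree with $w$ in at least $a$ positions. For $h\in H$ and $f_0\in\mathcal C_t$, take the line
$$\{e(w-h)-f_0:\ e\in E\}\subseteq X .$$
All its words coincide wherever $h=w$, which gives (c).

For each $h$, these lines partition $X$. Two distinct points $(e,f),(e',f')$ of a line determine $h$, because $(e-e')h=f-f'$ prescribes $h$ on more than $t$ positions. So the hypergraph is linear and $|H|$-regular.

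By (a), each $h\in H$ agrees with $w$ in at most $2t$ positions. Hence $R=|H|\ge Z/2^{2t}\ge q^{\eta t/2}$ for large $q$. ∎

### 5.2 Covering a random set by lines

We need a form of Rödl's nibble [Röd85] that allows $L$ to be proportional to $\log R$.

**Lemma 7.** For each $\eta>0$ there is a $K>1$ with the following property. Consider a linear, $L$-uniform, $R$-regular hypergraph on $X$ with $L\ge2$ and $R\ge K^L$. Let $U$ contain each point independently with probability $2/3$. Then there is a random family of lines, depending on $U$, whose expected size is at most $(\frac23+\eta)|X|/L$ and which leaves at most $\eta|X|$ points of $U$ uncovered in expectation.

*Proof.* It suffices to show that the conclusion eventually holds along every sequence of hypergraphs with $R^{1/L}\to\infty$. Call a quantity *negligible* if the $L$th root of its absolute value tends to zero. The quantity $1/R$ is negligible. Negligibility is preserved by square roots, sums of boundedly many terms, and factors $2^{O(L)}$.

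Fix a small $\theta>0$. Put $p_j=\frac23e^{-\theta j}$ and $\pi_j=\theta/(Rp_j^{L-1})$. For fixed $j$, $\pi_j$ is negligible. Start with $U_0=U$. In round $j$, select each line contained in $U_j$ independently with probability $\pi_j$. Remove the points of the selected lines to obtain $U_{j+1}$.

We claim that, for all fixed $j$ and $C$, uniformly over sets $A$ with $|A|\le CL$,
$$\Pr[A\subseteq U_j]=p_j^{|A|}+\text{negligible}.\tag{8}$$
This is exact for $j=0$. Suppose it holds for $j$ and every $C$. Let $I$ be the indicator of $A\subseteq U_j$, and let $Y$ count the lines inside $U_j$ that meet $A$.

By linearity, $O(L^2)$ lines meet $A$ more than once, and $|A|R-O(L^2)$ lines meet it exactly once. Each of the latter shares a point outside $A$ with $O(L^2)$ of the others. Apply (8) to the union of $A$ with up to two lines. This gives
$$\mathbb E[I\,(Y/R)^r]=p_j^{|A|}\big(|A|p_j^{L-1}\big)^r+\text{negligible}\qquad(r=0,1,2).$$
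Expanding the square and applying Cauchy–Schwarz shows that $\mathbb E\big[I\,\big|\pi_jY-\theta|A|\big|\big]$ is negligible. Since $Y\le|A|R$, the difference $|(1-\pi_j)^Y-e^{-\pi_jY}|\le\pi_j^2Y$ is also negligible. Therefore
$$\Pr[A\subseteq U_{j+1}]=\mathbb E[I(1-\pi_j)^Y]=p_j^{|A|}e^{-\theta|A|}+\text{negligible},$$
which proves (8).

Stop after a fixed number $J$ of rounds with $p_J\le\eta/2$. By (8), eventually $\mathbb E|U_J|\le\eta|X|$. The expected number of selected lines is
$$(1+o(1))\sum_{j<J}\frac{|X|R}Lp_j^L\pi_j\le(1+o(1))\,\frac23\cdot\frac\theta{1-e^{-\theta}}\cdot\frac{|X|}L .$$
This is within the required bound when $\theta$ is small. ∎

### 5.3 The reduction

Form the usual *conflict graph* of the formula: a triangle of literal occurrences for each clause, and edges between contradictory occurrences. It has $\nu=3m$ vertices and maximum degree at most 6. Its minimum vertex cover has size $2\nu/3$ if the formula is satisfiable, and at least $(2+\delta)\nu/3$ if it is far.

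Fix $\eta$ sufficiently small in terms of $\delta$, and take $q$ and $K$ from Lemmas 6 and 7. From now on $o(\cdot)$ refers to $\nu\to\infty$. Take the largest code length $b$ with $q^b\le\nu^{1/3}$, and the largest $L\le b$ with $K^L\le q^{\eta t/2}$. Then $b$, $t$ and $L$ are all $\Theta(\log\nu)$. Construct $X$ by Lemma 6, which takes polynomial time.

Inject the vertices uniformly at random into $B=\lceil\nu/|X|\rceil$ disjoint copies of $X$. Delete every edge that lies inside one copy, and every edge that joins the same two copies as another edge. The expected number of deleted edges is $O(\nu/B+\nu^2/B^2)=O(\nu^{2/3})$. So $o(\nu)$ edges are deleted with probability $1-o(1)$. Let $N$ be the number of remaining edges; then $\nu-o(\nu)\le N\le3\nu$.

Give each copy its own $bq$ coordinates, indexed by (position, symbol). Let $\phi(v)$ be the indicator vector of the word of $v$ in the coordinates of its copy. Inner products within a copy then count agreements. For each remaining edge $uv$, create the point $\phi(u)+\phi(v)$. Put
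$$k=\lfloor(\tfrac23+2\eta)\nu/L\rfloor+1=O(m/\log m).$$

**Satisfiable formulas.** The image of a fixed cover of size $2\nu/3$ is a uniformly random set of that size. Couple it with an independent $2/3$-sample $U$ of all positions, so that the two sets differ in $o(\nu)$ positions with probability $1-o(1)$.

Apply Lemma 7 independently in each copy. Discard redundant lines, so that each copy uses at most $|X|$ lines. The total numbers of lines and of uncovered points both have variance at most $B|X|^2=O(\nu^{4/3})$. By Chebyshev's inequality, with probability $1-o(1)$, at most $k-1$ lines contain all but $3\eta\nu$ vertices of the cover.

Assign each edge to a selected line containing one of its endpoints. Put the at most $18\eta\nu$ leftover edges in one more cluster. All coordinates are nonnegative, so by (c) any two points assigned to the same line have inner product at least $(\frac43-\eta)t$. Hence
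$$G_k\ge(\tfrac43-\eta)t(N-18\eta\nu)\ge\tfrac43tN-27\eta t\nu .$$

**Far formulas.** Suppose a partition has gain at least $G^*:=\frac43tN-28\eta t\nu$. We derive a small vertex cover.

Two distinct edges touch at most one common copy. Call them *close* if their endpoints in a common copy are close words. For a cluster $C$, let $f_C$ be the average, over $p\in C$, of the number of points of $C$ that are not close to $p$. This count includes $p$ itself.

A point has inner product $2b$ with itself, and $b$ with each of the at most 10 edges sharing a vertex with it. Its other inner products are at most $(\frac43+\eta)t$ for close edges and at most $\frac65t$ otherwise. Therefore
$$\operatorname{gain}(C)\le12b+(\tfrac43+\eta)t|C|-\tfrac2{15}tf_C .$$
Since $b/t$ is constant and $k=o(\nu)$, summing over clusters gives
$$\tfrac2{15}\sum_Cf_C\le(31\eta+o(1))\nu .$$

We claim that the edges in $C$ can be covered by at most $L+1+3f_C$ vertices. This is trivial if $f_C\ge|C|/2$.

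Otherwise choose $p\in C$ with at most $f_C$ non-close partners. More than $|C|/2$ points are close to $p$, so one of them, $p'$, has at most $2f_C$ non-close partners. All but $3f_C$ edges of $C$ are then close to both $p$ and $p'$. Let $X_0$ be the copy shared by $p$ and $p'$, and let $p''$ be close to both.

- If $p''$ touches $X_0$, its endpoint there is close to the endpoints of both $p$ and $p'$. By (b), there are at most $L$ such vertices.
- Otherwise $p''$ joins the other copy of $p$ to the other copy of $p'$. There is at most one such edge.

This proves the claim. Adding one vertex for each deleted edge gives a vertex cover of size at most
$$k(L+1)+3\sum_Cf_C+o(\nu)\le(\tfrac23+700\eta+o(1))\nu .$$
For $\eta<\delta/2100$ this is a contradiction. So $G_k<G^*$.

Finally, scale all points by $1/\sqrt b$. They then have squared norm 2, and both the threshold and the gap are $\Theta(N)$. This proves Proposition B. ∎

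## 6. Proof of Proposition C

The independence number of the conflict graph is
$$\max_{z\in\{0,1\}^\nu}\Big(\sum_vz_v-\sum_{\text{edges }uv}z_uz_v\Big).$$
Substitute $z_v=(1+x_v)/2$ and drop the constant term. Multiply the linear part by the average of $\nu$ new $\pm1$ variables. The maximum is unchanged: that average may be taken to be $\pm1$, and its sign can be absorbed into $x$.

We obtain a form $x^TAx$ in $r=2\nu$ variables, where $A$ is symmetric with zero diagonal and absolute row sums at most 2. Write its maximum over $\{\pm1\}^r$ as $\lambda r$. Then $0\le\lambda\le2$. The number $\lambda$ has a known value in the satisfiable case, and is smaller by at least $\delta/6$ in the far case.

Choose vectors $y_1,\dots,y_r\in\mathbb R^r$ with Gram matrix $4I+A$, and take the $2r$ points $\pm y_i$. We show that $G_2=8+2\lambda$, which proves the proposition.

For a partition $(S,\bar S)$, put $x_i=\mathbf 1[y_i\in S]-\mathbf 1[-y_i\in S]$, and let $\sigma r$ be the size of the support of $x$. If $\sigma=0$, the gain is zero. Otherwise both sides have at least $\sigma r$ points, and the gain is
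$$(4\sigma r+x^TAx)\frac{2r}{|S||\bar S|}\le\frac2{2-\sigma}\Big(4+\frac{x^TAx}{\sigma r}\Big).$$
The row sums give $x^TAx\le2\sigma r$, and multilinearity gives $x^TAx\le\lambda r$.

If $\sigma\le1/2$, the first bound shows that the gain is at most 8. If $\sigma\ge1/2$, then
$$4+\lambda/\sigma\le4+\lambda+2\lambda(1-\sigma)\le(4+\lambda)(2-\sigma),$$
so the gain is at most $8+2\lambda$. A maximizing sign vector attains this value. ∎
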